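\documentclass[10pt, leqno, a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Kos}{Kos}
\newcommand{\eps}{\varepsilon}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\RG}{\mathbf{R}\Gamma}

\swapnumbers
\theoremstyle{definition}
\newtheorem{Le}{Lemma}[section]
\newtheorem{Def}[Le]{Definition}
\newtheorem{Rem}[Le]{Remark}
\newtheorem{Cor}[Le]{Corollary}
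\newtheorem{Theo}[Le]{Theorem}
\newtheorem{Prop}[Le]{Proposition}
\newtheorem{Sit}[Le]{Situation}

\begin{document}

\title{Dagger closure in rings containing the rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 13A35, 14B05; Secondary 13A18, 13D45, 14F17}

\begin{abstract}
We prove that a domain essentially of finite type over a field of characteristic zero is of klt type if and only if dagger closure is trivial in all of its local rings. No $\QQ$-Gorenstein hypothesis is needed, and for affine domains over an uncountable field it is not necessary to localise. We also prove that the absolute integral closure of an excellent local domain containing $\QQ$ is almost Cohen-Macaulay. This answers a question of Roberts, Singh and Srinivas in equal characteristic zero.
\end{abstract}

\maketitle

\section*{Introduction}
Let $R$ be a domain with absolute integral closure $R^+$. The dagger closure $I^\dagger$ of an ideal $I$ consists of those $f\in R$ for which $(IR^+:f)$ contains elements of arbitrarily small valuation. It goes back to Hochster and Huneke \cite{HH}, who identified it with tight closure for complete local domains of positive characteristic. Brenner and St\"abler showed that $I^\dagger=I$ for all ideals of a regular domain containing a field (\cite[Theorem 2.5]{BS}).

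In this paper we determine the rings of characteristic zero for which their conclusion holds. A domain essentially of finite type over a field of characteristic zero has trivial dagger closure in all of its local rings \emph{if and only if it is of klt type} (Theorem \ref{main}). The ``if'' part also holds for noetherian domains containing $\QQ$ whose complete local rings are of klt type, so it contains the characteristic zero case of \cite[Theorem 2.5]{BS}. More generally, multiplier ideals multiply $I^\dagger$ into $I$ (Corollary \ref{kltclosed}).

For the converse one has to construct small elements of $R^+$, and few constructions have been available in characteristic zero. Roberts, Singh and Srinivas asked whether the image of $H^i_\fm(R)$ in $H^i_\fm(R^+)$ is almost zero for $i<\dim R$ (\cite[Section 1]{RSS}). They used the Albanese map to treat the degree zero part of $H^2_\fm(R)$ for graded rings. Graded rings of dimension two are treated in \cite{BS2}, and certain section rings of abelian varieties in \cite{St}. To our knowledge the general case has remained open (cf.\ \cite[Section 2]{Pat}), in contrast to positive and mixed characteristic (\cite{HHbig}, \cite{BhCM}). We show that the higher direct images of the structure sheaf under an alteration are killed on finite covers by small elements (Theorem \ref{vanishing}). It follows that $R^+$ is almost Cohen-Macaulay for every excellent local domain containing $\QQ$ and every real valuation (Theorem \ref{almostCM}). We also obtain a Brian\c{c}on-Skoda theorem for dagger closure and a characterisation of rational singularities.

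For $\QQ$-Gorenstein rings, klt singularities are characterised by the $F$-regularity of their reductions modulo $p$ (see \cite{HW}, \cite{Ta}). Without this hypothesis, Ajit and Apsley \cite{AA} characterise klt type by a uniform lower bound on the $F$-signatures of the reductions. Our arguments do not pass to positive characteristic.

Several ingredients are modelled on earlier work. Multisections of torsors are used to study dagger closure over curves in \cite{BS2}. Killing cohomology by reduction to relative curves is a strategy of Bhatt \cite{Bhp}. Our use of Koszul complexes follows the proofs of the Brian\c{c}on-Skoda theorem in \cite{LT} and \cite[9.6]{Laz}. Proposition \ref{finitistic} is an analogue of a theorem of Aberbach, Huneke and Polstra \cite{AHP}, and the use of an uncountable field follows Murthy's argument for weak $F$-regularity. The properties of the cohomology of a resolution used in Section 5 underlie the closure operations of Epstein, McDonald, R.G.\ and Schwede \cite{EMRS}.

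\section{Preliminaries}
All rings contain $\QQ$. In this section we fix terminology and introduce a notion of smallness by degree, which we then compare with smallness by valuations.

\begin{Def}[{\cite[Definition 1.4]{BS}}]
Let $I$ be an ideal of a domain $R$. An element $f\in R$ lies in $I^\dagger$ if for each valuation $\nu$ of rank at most one on $R^+$ and each $\eps>0$ some $a\in R^+$ satisfies $\nu(a)<\eps$ and $af\in IR^+$.
\end{Def}

Only valuations which are non-negative on $R^+$ matter, and $I^\dagger\subseteq (IS)^\dagger$ for every extension of domains $R\subseteq S$ (\cite[Remark 1.5, Lemma 1.7]{BS}).

\begin{Def}
Let $R$ be an excellent normal local domain with a dualising complex. A \emph{boundary} is an effective $\QQ$-divisor $\Delta$ such that $K_R+\Delta$ is $\QQ$-Cartier. Its multiplier ideal is $\mathcal J(R,\Delta)=H^0(Y,\lceil K_Y-\pi^*(K_R+\Delta)\rceil)$, where $\pi\colon Y\to \Spec R$ is a log resolution. The ring $R$ is of \emph{klt type} if $\mathcal J(R,\Delta)=R$ for some boundary. A domain is of klt type if all its local rings are.
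\end{Def}

We usually omit pullbacks of divisors from the notation. For a regular scheme $Y$ and a divisorial valuation $v$ centred on $Y$, we write $\alpha_Y(v)$ for the log discrepancy. We need Kawamata-Viehweg vanishing and its local dual in the following generality.

\begin{Theo}[{Murayama \cite[Theorems A and B]{Mu}}]\label{KV}
Let $(R,\fm)$ be an excellent local domain of dimension $d$. Let $Z\to\Spec R$ be projective, surjective and generically finite, with $Z$ regular and integral. Let $N$ be a relatively nef $\QQ$-divisor on $Z$.
\begin{enumerate}[(a)]
\item If $R$ has a dualising complex and the fractional part of $N$ has simple normal crossing support, then $H^i(Z,K_Z+\lceil N\rceil)=0$ for $i>0$.
\item If $N$ is Cartier, then $H^i_\fm(\RG(Z,\OO_Z(-N)))=0$ for $i<d$.
\end{enumerate}
\end{Theo}

\begin{Sit}\label{sit}
Let $k$ be a field and $A=k[t_1,\dots,t_d]$ with $d\geq1$. Let $\Omega\supseteq A^+$ be an algebraic closure of the field of fractions $Q(A)$. For $0\neq a\in A^+$ put $\deg a=\max_v(-v(a))$, where $v$ runs through the extensions to $\Omega$ of the valuation $-\deg$ of $Q(A)$. This extends the total degree and is invariant under conjugation over $Q(A)$. Moreover, $\deg ab\leq\deg a+\deg b$ and $\deg a^{1/n}=\frac1n\deg a$.

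An element of an $A^+$-module is \emph{negligible} if it is annihilated by non-zero elements of $A^+$ of arbitrarily small degree. A module is negligible if all its elements are. Negligible modules are stable under subquotients, extensions and direct limits. In particular, we may work in the abelian category of $A^+$-modules modulo negligible ones.
\end{Sit}

An arbitrary valuation is not bounded linearly in terms of the degree. We get around this by moving the annihilators into general position.

\begin{Le}\label{move}
In Situation \ref{sit} let $R\subseteq A^+$ be a finite $A$-algebra, $I\neq0$ an ideal of $R$, and $f\in R$ an element which is negligible in $A^+/IA^+$. Put $J=(IA^+:f)$. Then there is $0\neq c\in A$ which is integral over $J^n$ for all $n$. In particular, $f\in(IR')^\dagger$ for every domain $R'\supseteq R$.
\end{Le}
\begin{proof}
Let $K=Q(R)$ and $e=[K:Q(A)]$. Let $y\in R$ be a primitive element with minimal polynomial $F(t,T)\in A[T]$, and put $F'=\partial F/\partial T$. Choose $0\neq c\in A$ with $c\in I$, $c\in F'(t,y)R$ and $cR\subseteq A[y]$. By the valuative criterion (\cite[6.8]{SH}) it suffices to show $c\in J^nV$ for each valuation ring $V\supseteq A^+$ of $\Omega$. Let $\nu$ be its valuation and $B$ the localisation of $A^+$ at its centre. As $c\in J$, we may assume that $c$ is not a unit in $B$. Note that $B$ is henselian, since monic polynomials over $B$ split.

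We claim that for $u\in\mathbb Z^d$ there is a $k$-algebra homomorphism $g_u\colon A^+\to B$ with $g_u(t)=t':=t+c^4u$ and $g_u(r)\equiv r \bmod cB$ for all $r\in R$. The element $w=F'(t',y)$ is congruent to $F'(t,y)$ modulo $c^4$, so it divides $c$ in $B$. Hence
\[F(t',y+wZ)=w^2\bigl(b+Z+Z^2G(Z)\bigr)\quad\text{with } b\in c^2B,\ G\in B[Z].\]
Hensel's lemma gives a root in the maximal ideal, which then lies in $bB$. We obtain $g_u\colon A[y]\to B$, congruent to the inclusion modulo $c^2$. In particular $g_u(c)\in c(1+cB)$. So $g_u(r)=g_u(cr)/g_u(c)$ extends $g_u$ to $R$ with the required congruence. It extends further to $A^+$ because $B$ is integrally closed in $\Omega$. This proves the claim. Since $c\in I$, applying $g_u$ to a relation $af\in IA^+$ gives $g_u(a)f\in IB$. Thus $g_u(J)\subseteq JB$.

Now take $0\neq a\in J$ with $\deg a\leq 1/(4en)$ and let $l=[K(a):K]$. The norm $h\in A$ of $a$ from $K(a)$ to $Q(A)$ has degree $\delta\leq l/(4n)$. As a polynomial in $u$, the expression $h(t+c^4u)$ has a coefficient in $k^\times c^{4\delta}$. Its coefficients are $\QQ$-linear combinations of its values on $\mathbb Z^d$. Hence $\nu(g_u(h))\leq4\delta\nu(c)$ for some $u$. The $l$ conjugates of $a$ over $K$ lie in $J$, and their product divides $h$ in $A^+$. So one of them, say $a'$, satisfies $n\nu(g_u(a'))\leq\nu(c)$. Therefore $c\in J^nV$.

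For the last assertion embed $A^+$ in $R'^+$. If $\nu$ is a non-negative real valuation on $R'^+$, then $J$ contains an element of value at most $\nu(c)/n$ for every $n$.
\end{proof}

\section{Almost vanishing of cohomology}
We keep Situation \ref{sit}. A \emph{model} is an integral projective $k$-scheme $Y$ with a generically finite surjection to $\PP^d\supseteq\Spec A$ and a $Q(A)$-embedding of its function field in $\Omega$. Morphisms of models respect these data. We write $H$ for the pullback of the hyperplane at infinity and $Y^\circ$ for its complement. For $V\subseteq Y^\circ$ open, $V^+$ denotes the normalisation of $V$ in $\Omega$. Its cohomology groups are $A^+$-modules, and they are the direct limits of those of the normalisations in finite extensions.

All our small elements come from the following proposition.

\begin{Prop}\label{H1}
Let $N$ be a globally generated Cartier divisor on a model $Y$. Then every $\xi\in H^1(Y,\OO(N))$ is negligible in $H^1(Y^{\circ+},\OO(N))$.
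\end{Prop}
\begin{proof}
Fix a rational $\eps>0$ and an ample divisor $L$ on $Y$. Choose a rational $\delta>0$ with
\begin{equation}\label{delta}
d\,\delta\,\bigl(L\cdot(\eps H+N)^{d-1}\bigr)<\eps^d(H^d).
\end{equation}
Let $0\to\OO(N)\to\mathcal E\to\OO\to0$ be the extension with class $\xi$. Let $P\to Y$ be the bundle of lines in $\mathcal E$, and $\Sigma\cong Y$ the section given by $\OO(N)$. The tautological subbundle of $\mathcal E$ on $P$ maps isomorphically onto $\OO(-\Sigma)\subseteq\OO$, and $\Sigma|_\Sigma\sim-N$. The bundle $\mathcal E^\vee(N)$ is an extension of nef line bundles, hence nef. So $\Sigma+N$ is nef and $\Sigma+N+\delta L$ is ample (\cite[6.2.B]{Laz}).

Let $Z\in|m(\Sigma+N+\delta L)|$ be general, with $m$ large and divisible. Then $Z$ is integral by Bertini's theorem. It contains no fibre of $P\to Y$, since containing a given fibre imposes more than $d$ conditions. So $Z\to Y$ is finite of degree $m$, and we regard $Z$ as a model with $Z^{\circ+}=Y^{\circ+}$. Put $D=\Sigma|_Z$. The inclusion $\OO_Z(-D)\subseteq\OO_Z$ lifts to $\mathcal E$, which means that
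\begin{equation}\label{dies}
\xi\text{ maps to zero in }H^1(Z,\OO(N+D)).
\end{equation}

As a subscheme of $\Sigma\cong Y$, the divisor $D$ is a member of $|m\delta L|$, and $\OO_D(-D)\cong\OO_D(N)$. Since $N$ is globally generated, we get for large and divisible $j$
\begin{align*}
h^0(Z,j\eps H-jD)&\geq h^0(Z,j\eps H)-\sum_{i=0}^{j-1}h^0(D,j\eps H+iN)\\
&\geq h^0(Z,j\eps H)-j\,h^0(D,j(\eps H+N))\\
&=\frac{mj^d}{d!}\Bigl(\eps^d(H^d)-d\,\delta\,\bigl(L\cdot(\eps H+N)^{d-1}\bigr)\Bigr)+O(j^{d-1}).
\end{align*}
The last line is asymptotic Riemann-Roch for nef divisors. By \eqref{delta} there is a non-zero rational function $b$ on $Z$ which is a section of $\OO_Z(j\eps H-jD)$. Let $a=b^{1/j}$. Then $a\in A^+$, $\deg a\leq\eps$, and $a$ is a section of $\OO(-D)$ on the normal scheme $Y^{\circ+}$. Hence multiplication by $a$ factors there as $\OO(N)\subseteq\OO(N+D)\to\OO(N)$. By \eqref{dies} it annihilates $\xi$.
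\end{proof}

\begin{Theo}\label{vanishing}
Let $g\colon Y'\to Y$ be a morphism of models, $V\subseteq Y^\circ$ an open set, $V'=g^{-1}(V)$, and $\LL$ a line bundle on $V^+$. Then $H^i(V^+,\LL)\to H^i(V'^+,\LL)$ has negligible kernel and cokernel for all $i$. In particular, $H^i(Y'^{\circ+},\OO)$ is negligible for $i>0$.
\end{Theo}
\begin{proof}
Call $g$ acyclic if the assertion holds for all $V$ and $\LL$. By a \v Cech argument it suffices to consider affine $V$. Then $\LL$ is a direct summand of a free module, and $H^0(V'^+,\OO)=H^0(V^+,\OO)$ as $g$ is proper. So $g$ is acyclic as soon as $H^i(V'^+,\OO)$ is negligible for affine $V$ and $i>0$.

Suppose first that the fibres of $g$ have dimension at most one. Then only $i=1$ occurs. After replacing $Y'$ by a finite cover, a given class comes from $\eta\in H^1(V',\OO)=H^0(V,R^1g_*\OO_{Y'})$. Choose $N$ very ample on $Y$ such that $(R^1g_*\OO_{Y'})(N)$ is globally generated and $H^2(Y,(g_*\OO_{Y'})(N))=0$. By the Leray spectral sequence $H^1(Y',\OO(N))$ surjects onto $H^0(Y,(R^1g_*\OO_{Y'})(N))$. Hence $\eta=\sum s_j\xi_j$ with $\xi_j\in H^1(Y',\OO(N))$ and $s_j\in H^0(V,\OO(-N))$. By Proposition \ref{H1}, $\eta$ is negligible on $V'^+$.

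In general embed $Y'$ in $\PP^n\times Y$ such that no coordinate $z_i$ vanishes identically on $Y'$. Let $\varphi_1,\dots,\varphi_l\in\Omega$ be the quotients $z_i/z_j$. Put $Y_0=Y$, and let $Y_j\subseteq Y_{j-1}\times\PP^1$ be the closure of the $\Omega$-valued point given by the generic point and $\varphi_j$. The fibres of $Y_j\to Y_{j-1}$ have dimension at most one, so $Y_l\to Y$ is acyclic. At each point of $Y_l$ the $z_i$ are totally ordered by divisibility. Hence $Y_l\to Y$ factors through $Y'$, and the same construction starting from $Y'$ also ends in $Y_l$. So $Y_l\to Y'$ is acyclic too, and therefore $g$ is acyclic.

The last assertion is the case $Y=\PP^d$.
\end{proof}

\begin{Cor}\label{generated}
Let $Y$ be a model and suppose that non-zero elements $f_1,\dots,f_r\in A^+$ generate an invertible ideal sheaf $\NN$ on $Y^{\circ+}$. Then $H^i(Y^{\circ+},\NN)$ is negligible for $i>0$.
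\end{Cor}
\begin{proof}
By normality the roots $f_j^{1/n}$ generate an invertible ideal $\NN_n$ with $\NN_n^n=\NN$. They define a morphism to $\PP^{r-1}$. Pulling back the linear resolution of the $n$th power of the irrelevant ideal gives an exact sequence
\[0\to(\NN_n^{1-r})^{\oplus b_{r-1}}\to\dots\to(\NN_n^{-1})^{\oplus b_1}\to\OO^{\oplus b_0}\to\NN\to0.\]
Multiplication by $f_1^{j/n}$ on $\NN_n^{-j}$ factors through $\OO$. By Theorem \ref{vanishing} it follows that $f_1^{r^2/n}H^i(Y^{\circ+},\NN)$ is negligible for $i>0$. Now let $n$ tend to infinity.
\end{proof}

We shall also need a dual version. A valuation $v$ of $\Omega$ is \emph{divisorial} if its restriction to $Q(A)$ is. Let $\gamma$ be a rational $d$-form defined over a finite extension $K$ of $Q(A)$. If $v|_K=\kappa\ord_F$, we put $\ell_v(\gamma)=\kappa(1+\ord_F\gamma)$. By the Hurwitz formula this does not depend on $K$. We have $\ell_v(b\gamma)=v(b)+\ell_v(\gamma)$, and $\gamma$ is regular along $F$ if and only if $\ell_v(\gamma)>0$.

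\begin{Le}\label{trace}
Let $T$ be a localisation of a normal finitely generated $A$-subalgebra of $\Omega$, and $K=Q(T)$. Let $\gamma=s^{1/n}\theta$, where $s\in K^\times$ and $\theta\neq0$ is a $d$-form over $K$. For each $\eps>0$ there is $0\neq a\in A^+$ with $\deg a\leq\eps$ such that the following holds for all sufficiently large finite extensions $K'$ of $K$ and all $b\in K'$.

If $\ell_v(b\gamma)>0$ for all $v$ lying over height one primes of $T$, then $\ell_v(\Tr_{K'/K}(ab)\gamma)>0$ for all divisorial $v$ which are non-negative on $T$.

The latter property is inherited by non-zero multiples of $a$ in $A^+$.
\end{Le}
\begin{proof}
The last sentence is clear. Since $\ell_v(\gamma)$ only depends on $v|_K$, the conclusion is preserved by the trace from $K(s^{1/n})$ to $K$. Replacing $T$ by its normalisation in $K(s^{1/n})$, we may thus assume that $\gamma$ is defined over $K$.

Write $T$ as a localisation of $\OO(V)$, with $V\subseteq Y^\circ$ affine open in a normal model. Let $Y'\to Y$ be a resolution and $V'$ the preimage of $V$. Put $C=\RG(V',\OO)\otimes T$ and $C^+=\RG(V'^+,\OO)\otimes T$. By Theorem \ref{vanishing} the cone $C'$ of $T^+\to C^+$ is bounded with negligible cohomology. As $C$ is represented by a bounded above complex of finite free modules, $\Hom_{D(T)}(C,C')$ is negligible. So for some $a\neq 0$ of degree at most $\eps$, the map $C\to C^+$ multiplied by $a$ lifts to $T^+$. It then factors through the normalisation $T'$ of $T$ in any sufficiently large $K'$. We obtain $\psi\colon C\to T'$ with $\psi(1)=a$.

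The hypothesis on $b$ says that $b\gamma\in\omega_{T'}$. Hence $y\mapsto\Tr(yb)\gamma$ is a $T$-linear map $\varphi\colon T'\to\omega_T$. By Grothendieck duality the composite $C\to T'\to\omega_T\to\omega_T^\bullet[-d]$ corresponds to an element of $H^0(V',\omega_{V'})\otimes T$, whose image in $\omega_T$ is $\varphi(a)$. Here $\omega_T^\bullet$ is the localised dualising complex of $V$. So the form $\Tr(ab)\gamma$ is regular on the resolution of $\Spec T$, and the conclusion follows.
\end{proof}

\section{Dagger closure in domains of klt type}
We now show that dagger closure is trivial in rings of klt type. This section is independent of the previous one. Throughout, $(R,\fm)$ is an excellent normal local domain of dimension $d\geq1$ with a dualising complex, and $\nu$ is a real valuation on $R^+$ which is non-negative on $R$ and positive on $\fm$.

\begin{Le}\label{izumi}
Let $Y\to\Spec R$ be a projective resolution whose closed fibre is supported on a simple normal crossing divisor. There is $\kappa>0$ such that, for all $0\neq h\in R$, the multiplicity of $\dv_Yh$ at any point is at most $\kappa\nu(h)$. Consequently, $v(h)\leq\kappa\nu(h)\alpha_Y(v)$ for all divisorial $v$ centred on $Y$.
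\end{Le}
\begin{proof}
Let $E_i$ be the components of the closed fibre. Write $\dv_Yh=D+\sum e_iE_i$, where $D$ contains no $E_i$. By Izumi's theorem in the form of \cite{Rees}, the $e_i$ are bounded by a constant times the $\fm$-adic order of $h$, hence by a constant times $\nu(h)$. The same then holds for the degree of the effective divisor $D|_{E_i}\sim-\sum_j e_jE_j|_{E_i}$ in a fixed projective embedding. This degree bounds the multiplicity of $D$ at the closed points of $E_i$. Every closed point of $Y$ lies on some $E_i$, so the first assertion follows by semicontinuity. The second is the standard bound of $v(h)$ by $\alpha_Y(v)$ times the multiplicity at the centre of $v$ (\cite[Section 5]{JM}).
\end{proof}

\begin{Prop}\label{split}
Let $\Lambda$ be a $\QQ$-Cartier $\QQ$-divisor on $\Spec R$, $Y$ a log resolution, and $0\neq c\in H^0(Y,\lceil K_Y-\Lambda\rceil)\subseteq Q(R)$. There is $\eps>0$ with the following property. For every finite extension $R\subseteq S\subseteq R^+$ and every $a\in S$ with $\nu(a)<\eps$, there is an $R$-linear map $\varphi\colon S\to R(\lceil K_R-\Lambda\rceil)$ with $\varphi(a)=c$.
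\end{Prop}
\begin{proof}
Passing to a higher resolution, we may assume that Lemma \ref{izumi} applies and that $K_Y-\Lambda+\dv c$ has simple normal crossing support. Its coefficients are at least $\beta-1$ for some $0<\beta\leq1$. Put $\eps=\beta/(\kappa d)$.

We may enlarge $S$ to the normalisation of $R$ in a Galois extension of degree $n$. Let $\fa\subseteq S$ be the ideal generated by the conjugates $\sigma(a)$. Let $\mu<\eps$ be the least value of $\nu$ on them, and suppose that it is attained for exactly $i$ automorphisms $\sigma$. The $i$th elementary symmetric function $h$ of the $\sigma(a)$ lies in $R\cap\fa^i$ and has $\nu(h)=i\mu$. For every divisorial $v$ centred on $Y$ we get
\begin{equation}\label{subklt}
\alpha_Y(v)+v\bigl(K_Y-\Lambda+\dv c-\tfrac di\dv h\bigr)\geq(\beta-\kappa d\mu)\,\alpha_Y(v)>0.
\end{equation}

Let $Z$ be a projective log resolution of $(\Spec S,\Lambda,\fa)$ dominating $Y$, and write $\fa\OO_Z=\OO_Z(-G)$. In a finite extension log discrepancies are multiplied by ramification indices. Since $iG\leq\dv h$, it follows from \eqref{subklt} that all coefficients of $K_Z-\Lambda+\dv c-dG$ exceed $-1$. Thus $c$ is a section of $\mathcal M(-dG)$, where $\mathcal M=\OO_Z(\lceil K_Z-\Lambda\rceil)$.

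The closed fibre of $Z$ has dimension less than $d$. So $d$ general $\QQ$-linear combinations of the $\sigma(a)$ generate $\OO_Z(-G)$. They give an exact Koszul complex
\[0\to\mathcal M\to\mathcal M(-G)^{\oplus d}\to\dots\to\mathcal M(-(d-1)G)^{\oplus d}\to\mathcal M(-dG)\to0.\]
Its terms have no higher cohomology by Theorem \ref{KV}(a), so it is exact on global sections. Hence $c=\sum_\sigma\sigma(a)b_\sigma$ with $b_\sigma\in H^0(Z,\mathcal M)$.

The $b_\sigma$ lie in the set $M$ of those $b\in Q(S)$ which satisfy $v(b)>-1-v(K_R-\Lambda)$ whenever $v$ extends the normalised valuation of a height one prime of $R$. This is a Galois stable $S$-module with $M\cap Q(R)=R(\lceil K_R-\Lambda\rceil)$. Put $b=\frac1n\sum_\sigma\sigma^{-1}(b_\sigma)\in M$. Then $\varphi(y)=\Tr(by)$ has the required properties.
\end{proof}

\begin{Cor}\label{kltclosed}
We have $\mathcal J(R,\Delta)\,I^\dagger\subseteq I$ for every boundary $\Delta$ and every ideal $I\subseteq R$. Moreover, let $R'$ be a noetherian domain such that, for each maximal ideal, the localisation or its completion is of klt type. Then $I^\dagger=I$ for every ideal $I\subseteq R'$.
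\end{Cor}
\begin{proof}
Apply Proposition \ref{split} to $\Lambda=K_R+\Delta$ and $0\neq c\in\mathcal J(R,\Delta)$, noting that $R(\lceil-\Delta\rceil)\subseteq R$. If $f\in I^\dagger$, then $af\in IS$ for some finite extension $S$ and some $a\in S$ with $\nu(a)<\eps$. Applying $\varphi$ gives $cf\in I$. The second assertion follows from the first by \cite[Lemma 1.7]{BS} and faithful flatness of completion.
\end{proof}

Only one valuation was used. So the corollary also holds for the original dagger closure of \cite{HH}, which is defined by a fixed valuation.

\section{Domains in which dagger closure is trivial}
We turn to the converse. We first construct a negligible element in the injective hull of the residue field, and then move it to a module of finite length.

\begin{Sit}\label{sit2}
In Situation \ref{sit} let $k$ be algebraically closed, $R\subseteq A^+$ a normal finite $A$-algebra and $K=Q(R)$. Let $\fm$ be a maximal ideal, corresponding to the point $x$. Assume that $R_\fm$ is not of klt type, but that $R_\fp$ is for all primes $\fp\subsetneq\fm$. Then $d\geq2$. Put $X=\Spec R_\fm$ and $U=X\setminus\{x\}$.

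Let $\theta=dt_1\wedge\dots\wedge dt_d$ and $K_R=\dv\theta\geq0$. Consider the ideals $\fa_m=R(-mK_R)$. For divisorial $v$ centred on $X$ put
\[\sigma(v)=\inf_m\frac{v(\fa_m)}m,\qquad\lambda(v)=\ell_v(\theta)-\sigma(v).\]
We identify a prime divisor $E$ over $X$ with the valuation $\ord_E$.

On a variety of klt type the symbolic algebra of any Weil divisor is finitely generated (\cite{BCHM}; see \cite[Theorem 92]{Ko}). Fix $r$ such that $\fa_{rj}=\fa_r^j$ on $U$ for all $j$. Let $W\to\Spec R$ be the normalised blow-up of $\fa_r$ and write $\fa_r\OO_W=\OO_W(-rG)$. Over $U$ this morphism is small (\cite[Lemma 6.2]{KM}), so that $G=K_W$ and $W$ is klt there. We always have $\sigma(v)\leq v(G)$, and
\begin{equation}\label{onU}
\sigma(v)=v(G)\quad\text{and}\quad\lambda(v)>0\qquad\text{if $v$ is centred on }U.
\end{equation}
\end{Sit}

The next lemma uses the approximation technique of \cite{ELS} and \cite{JM}.

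\begin{Le}\label{divisor}
For each $q>0$ there is a prime divisor $E$ over $X$ with centre $x$ and $\lambda(E)<E(\fm)/q$.
\end{Le}
\begin{proof}
Otherwise $v(\fm)\leq q\lambda(v)$ for all divisorial $v$ centred on $X$. Let $Y\to X$ be a log resolution of $K_R$, $\fa_r$ and $\fm$. By \eqref{onU} the components of $\dv_Y\theta-G$ which do not lie over $x$ have coefficients greater than $-1$. Hence there are $\beta,\kappa>0$ with
\[\lambda(v)\geq\alpha_Y(v)+v(\dv_Y\theta-G)\geq\beta\alpha_Y(v)-\kappa v(\fm)\]
for all $v$. Together these inequalities give an integer $n$ with $\lambda\geq\alpha_Y/n$.

The $n$th asymptotic multiplier ideal $\mathcal J_n$ of $\fa_\bullet\OO_Y$ equals $\mathcal J((\fa_m\OO_Y)^{n/m})$ for some $m\geq2$. By subadditivity $\fa_{nj}\OO_Y\subseteq\mathcal J_n^j$ for all $j$ (\cite[11.2]{Laz}). Therefore
\[n\sigma(v)\geq v(\mathcal J_n)>\tfrac nm v(\fa_m)-\alpha_Y(v).\]
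It follows that
\begin{equation}\label{criterion}
\ell_v(\theta)>v(\fa_m)/m\quad\text{for all divisorial $v$ centred on }X.
\end{equation}
Let $h$ be a general linear combination of generators of $\fa_m$. By \eqref{criterion} and Bertini's theorem, $\Delta=\frac1m\dv h-K_R$ is a boundary with trivial multiplier ideal on $X$. This is a contradiction.
\end{proof}

We want to read off $\sigma(E)$ approximately from a two-dimensional local ring. For this we recall some facts on volumes. Let $D$ be a big $\QQ$-divisor on a smooth projective variety $Y$ of dimension $d$. For divisible $m$ let $Y_m\to Y$ resolve $|mD|$, and let $P_m$ be the pullback of $D$ minus $\frac1m$ times the fixed part. The push-forwards of the classes $P_m^{d-1}$ converge to the positive intersection product $\langle D^{d-1}\rangle$. By \cite[Theorems A and B]{BFJ} the volume is continuously differentiable on the big cone, with differential $d\langle D^{d-1}\rangle$. Moreover, for a prime divisor $E$ the number $\langle D^{d-1}\rangle\cdot E$ is the restricted volume $\vol_{Y|E}(D)$. If this number is positive, it is also the limit of $P_m^{d-1}\cdot E_m$, where $E_m$ is the strict transform (\cite[Theorems B and C]{ELMNP}).

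\begin{Prop}\label{slice}
Let $E$ be a prime divisor over $X$ with centre $x$, and let $\delta>0$. There are a two-dimensional normal local ring $R_\fm\subseteq T\subseteq K$, essentially of finite type over $R$, an element $s\in K^\times$ and $n\geq1$ such that:
\begin{enumerate}[(a)]
\item the valuation $v$ of any height one prime of $T$ is centred on $U$ and satisfies $v(s)/n\geq-\sigma(v)$;
\item $E$ is non-negative on $T$ and $E(s)/n\leq-\sigma(E)+\delta$.
\end{enumerate}
\end{Prop}
\begin{proof}
Choose $f_0,\dots,f_{d-1}\in\fm$ of the same value $j$ under $E$ whose quotients give a transcendence basis of $k(E)$. Put $\fb=(f_0,\dots,f_{d-1})+\fm^j$. Let $\overline X$ be the normalisation of $\PP^d$ in $K$, on which $H$ is ample. Extend $\fa_r$ to an ideal sheaf on $\overline X$, and extend $\fb$ by the unit ideal. Let $Y\to\overline X$ be a projective resolution on which $E$ is a divisor and on which these ideals become $\OO_Y(-rG)$ and $\OO_Y(-B)$. Then the support of $B$ is the fibre over $x$, and $-B$ is nef on this fibre. By the choice of $\fb$ we have $(-B)^{d-1}\cdot E\geq1$. Fix $e$ such that $eH-G-B$ is semiample and big. Its restriction to $E$ is big, because $-G|_E$ is nef.

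\emph{Step 1: a nef divisor of small degree on $B$.} Write $G=G'+G_x$, where $G_x$ collects the components over $x$. For $0\leq\tau\leq\tau_1:=E(G+B)$ put
\[D_\tau=eH-G'-\tau E=(eH-G-B)+(G_x+B-\tau E).\]
The last summand is effective and lies over $x$, so $D_\tau$ is big. The function $\mu(\tau)=\langle D_\tau^{d-1}\rangle\cdot E$ is continuous. For $\tau=\tau_1$ the last summand does not contain $E$, whence $\mu(\tau_1)\geq\vol_{Y|E}(eH-G-B)>0$.

Let $F$ be a component of $B$ with coefficient zero in $D_\tau$. Adding a positive multiple of $F$ to $mD_\tau$ creates no new sections, because all sections lie in the normal ring $R$. Hence $\langle D_\tau^{d-1}\rangle\cdot F=0$. This shows that $\mu(0)=0$ and $\langle D_\tau^{d-1}\rangle\cdot B=E(\fb)\mu(\tau)$. We can thus fix a rational $\tau$ such that $\mu=\mu(\tau)$ satisfies
\[0<4E(\fb)\mu^{1/(d-1)}<\delta.\]
Take $m$ sufficiently divisible, and let $P=P_m$ be the divisor on $Y_m$ associated with $D_\tau$. Writing again $E$ for the strict transform, we have
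\begin{equation}\label{mass}
P^{d-1}\cdot B\leq2E(\fb)\mu,\qquad P^{d-1}\cdot E\geq\mu/2.
\end{equation}
The base locus of $|mD_\tau|$ lies over $x$, and all sections of $mD_\tau$ lie in $\fa_m$. With \eqref{onU} this gives
\begin{equation}\label{values}
v(P)=-\sigma(v)\ \text{ for $v$ centred on }U,\qquad E(P)\leq-\sigma(E).
\end{equation}

\emph{Step 2: cutting down to a surface.} Let $s_0,\dots,s_{d-2}$ be general sections of the free divisor $mP$. They cut out a smooth curve with no component in $E$. Blow up this curve, and let $\Sigma$ be the generic fibre of the resulting morphism to $\PP^{d-2}$. It is a smooth projective surface over $L=k(u_1,\dots,u_{d-2})$ with function field $K$, defined in $Y_m\otimes_kL$ by the equations $s_i=u_is_0$. For divisors $D,D'$ on $Y_m$ we therefore have
\[(D\cdot D')_\Sigma=m^{d-2}\,(D\cdot D'\cdot P^{d-2}).\]
Since $P|_E$ is big, $E$ dominates $\PP^{d-2}$. So the pullback of $E$ to $\Sigma$ is a prime divisor $C_E$ defining the same valuation.

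Let $\Sigma\to\Sigma_0\to\overline X\otimes_kL$ be the Stein factorisation. The first map is birational and contracts the curves $C_1,\dots,C_l$ of $\Sigma$ which lie over $x$, among them $C_E$. Let $T$ be the local ring of $\Sigma_0$ at the image of $C_E$. It dominates $R_\fm$, and $\fm T$ is primary to its maximal ideal. So its height one primes lie over $U$.

The intersection matrix of the $C_i$ is negative definite. Let $N$ be the $\QQ$-divisor supported on them with $(P+N)\cdot C_i=0$ for all $i$. It is effective since $P$ is nef. As $B|_\Sigma$ is supported on the $C_i$ and $-B\cdot C_i\geq0$, we obtain on $\Sigma$
\[E(N)\,(-B\cdot C_E)\leq-B\cdot N=P\cdot B.\]
The Khovanskii-Teissier inequality on $E$ (\cite[1.6]{Laz}) and \eqref{mass} now yield
\[E(N)\leq\frac{P^{d-1}\cdot B}{(-B)\cdot P^{d-2}\cdot E}\leq\frac{2E(\fb)\mu}{(\mu/2)^{(d-2)/(d-1)}}<\delta.\]
Perturb $N$ to a $\QQ$-divisor $N'$ supported on the $C_i$ such that $E(N')<\delta$ and $(P+N')\cdot C_i<0$ for all $i$. Then $-(P+N')$ is ample over $\Spec T$. For suitable $n$ there is thus $s\in K^\times$ with $\dv s\geq n(P+N')$ over $\Spec T$, and with equality along $C_E$. Both assertions follow from \eqref{values}.
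\end{proof}

Put $\omega=R_\fm(K_R)$. Recall that $H^d_\fm(\omega)$ is the injective hull of the residue field.

\begin{Prop}\label{socle}
The socle of $H^d_\fm(\omega)$ is negligible in $H^d_\fm(\omega)\otimes_RR^+$.
\end{Prop}
\begin{proof}
Fix $\eps>0$, $0\neq c\in\fm$ and an integer $q$ with $\deg c^{1/q}\leq\eps$. Take $E$ as in Lemma \ref{divisor}. Apply Proposition \ref{slice} with $\delta=E(\fm)/q-\lambda(E)$ and put $\gamma=s^{1/n}c^{-1/q}\theta$. Then $\ell_E(\gamma)\leq0$. Lemma \ref{trace} for $(T,\gamma)$ provides an element $a$ of degree at most $\eps$ and a field $K'$ containing $a$ and $c^{1/q}$.

Cover the normalisation of $W\times_{\Spec R}U$ in $K'$ by finitely many affine open sets $\Spec T_j$ on which $rG=\dv s_j$. We choose the $T_j$ as localisations of finitely generated $A$-algebras. Apply Lemma \ref{trace} to each pair $(T_j,s_j^{-1/r}\theta)$. Taking a product we find one element $a'$ of degree at most $\eps$, and a field $K''\ni a'$, which work for all $j$. Let $S$ be the normalisation of $R_\fm$ in $K''$.

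Any $R_\fm$-linear map $\varphi\colon S\to R_\fm$ is of the form $y\mapsto\Tr_{K''/K}(by)$ with $b$ in the inverse different. This means that $v(b)>-1=-\lambda(v)$ whenever $v$ extends the normalised valuation of a height one prime of $R_\fm$. As $W$ is small over $U$, the height one primes of the $T_j$ lie over such primes. Hence $b'=\Tr_{K''/K'}(a'b)$ satisfies $v(b')+\lambda(v)>0$ for all divisorial $v$ centred on $U$. If $v$ lies over a height one prime of $T$, then Proposition \ref{slice}(a) gives
\[\ell_v(c^{1/q}b'\gamma)=v(b')+v(s)/n+\ell_v(\theta)\geq v(b')+\lambda(v)>0.\]
By the choice of $a$, the element $\varphi(aa'c^{1/q})=\Tr_{K'/K}(ac^{1/q}b')$ has value greater than $-\ell_E(\gamma)\geq0$ under $E$. So it lies in $\fm$.

Thus the map $R_\fm\to S$, $1\mapsto aa'c^{1/q}$, does not split. By Matlis duality it is not injective after tensoring with $H^d_\fm(\omega)$, so it kills the socle. Finally, $\deg aa'c^{1/q}\leq3\eps$.
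\end{proof}

\begin{Prop}\label{finitistic}
There are an $R_\fm$-module $M$ of finite length and $0\neq z\in M$ which is negligible in $M\otimes_RR^+$.
\end{Prop}
\begin{proof}
On $W^+$ we have the line bundle $\LL=\OO(G)$. For $j\geq0$ the ideal $\LL^{-j}$ is generated by the $(j/r)$th powers of generators of $\fa_r$. So its higher cohomology is negligible by Corollary \ref{generated}. Put $C=\RG(W^+,\LL)_\fm$ and $\omega^+=\omega\otimes_RR^+$. Since $z^r\fa_r\subseteq R_\fm$ for $z\in\omega$, there is a natural map $\omega^+\to C$. Its cone $C'$ has cohomology only in degrees $-1,\dots,d-1$.

\emph{Claim 1: $H^i_\fm(C)$ is negligible for $i<d$.} A given class comes from a finite normal cover of $W$ on which $G$ is Cartier. As $-G$ is relatively nef, the class dies on a resolution $W'$ of this cover by Theorem \ref{KV}(b). Hence it dies on $W'^+$, and Theorem \ref{vanishing} shows that it is negligible.

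\emph{Claim 2: for $-1\leq i\leq d-2$ the ideal $\mathfrak c_i=\{s\in R_\fm: sH^i(C')\text{ is negligible}\}$ is contained in no prime of height at most $i+1$.} We have $\fa_1H^0(C)\subseteq R^+_\fm$, as one checks in codimension one on finite normal covers. So the ideal $\fa_1\omega\subseteq R_\fm$ annihilates the cokernel of $\omega^+\to H^0(C)$. It also annihilates the kernel, since $hz\sum z_j\otimes b_j=z\otimes h\sum z_jb_j$ for $h\in\fa_1$ and $z\in\omega$. It lies in no prime of height one, which settles $i=-1,0$.

Let $i\geq1$ and let $\fp$ have height at most $i+1$. Then $\fp\in U$, and by smallness the fibre of $W$ over $\fp$ has dimension less than $i$. So $i$ general elements of $\fa_r$, viewed as sections of $\OO_W(-rG)$, have no common zero on this fibre. Their zero scheme is therefore annihilated by some $s\notin\fp$. Consider their Koszul complex
\[\LL\to(\LL^{1-r})^{\oplus i}\to\dots\to\LL^{1-ir}\]
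on $W^+$, placed in degrees $0,\dots,i$. Its hypercohomology is annihilated by $s^{i+1}$. The groups $H^{i+1-p}(W^+,\LL^{1-pr})$ with $1\leq p\leq i$ are negligible. So the $i$th hypercohomology surjects onto $H^i(W^+,\LL)$ modulo negligible modules. As $H^i(C')=H^i(C)$, we get $s^{i+1}\in\mathfrak c_i$, which proves the claim.

By prime avoidance there is a system of parameters $x_1,\dots,x_d$ with $x_1,\dots,x_{i+2}\in\mathfrak c_i$ for $-1\leq i\leq d-2$. Let $\mathsf K_n(-)$ denote the tensor product with the Koszul complex on $x_1^n,\dots,x_d^n$, placed in degrees $0,\dots,d$. The direct limit over $n$ computes local cohomology. After replacing the $x_j$ by powers, a socle generator of $H^d_\fm(\omega)$ comes from some $z_1\in H^d(\mathsf K_1\omega)$. Its image $z$ in the finite length module $M=H^d(\mathsf K_{2^d}\omega)$ is non-zero.

From now on we work modulo negligible modules. Let $Z\subseteq H^d(\mathsf K_1\omega^+)$ be the $R^+$-submodule generated by $z_1$. It maps to zero in $H^d_\fm(\omega^+)$ by Proposition \ref{socle}. We have $\mathsf K_1C\simeq\mathsf K_1\RG_\fm C$, so Claim 1 implies that $H^d(\mathsf K_1C)\to H^d_\fm(C)$ is injective. Hence $Z$ maps to zero in $H^d(\mathsf K_1C)$, and it is the image of some $Z'\subseteq H^{d-1}(\mathsf K_1C')$. Again by Claim 1, $H^{d-1}_\fm(C')\to H^d_\fm(\omega^+)$ is injective. So $Z'$ maps to zero in $H^{d-1}_\fm(C')$, and therefore in $H^{d-1}(C')$.

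The truncations of $C'$ induce increasing filtrations on the modules $H^{d-1}(\mathsf K_nC')$, compatible with the transition maps. For $-1\leq i\leq d-1$ the $i$th graded piece is a subquotient of $H^{d-1-i}(\mathsf K_nH^i(C'))$. The top piece embeds in $H^{d-1}(C')$, so $Z'$ lies in step $d-2$. In Koszul degree $p$, the transition $\mathsf K_n\to\mathsf K_{2n}$ multiplies each component by a product of $p$ distinct elements $x_j^n$. For $p=d-1-i$ and $i\leq d-2$, such a product involves one of $x_1,\dots,x_{i+2}$. Hence the transition is zero on the $i$th graded piece. After $d$ transitions $Z'$ maps to zero. So $Z$ maps to zero in $H^d(\mathsf K_{2^d}\omega^+)=M\otimes_RR^+$, that is, $z$ is negligible.
\end{proof}

We can now prove our main result.

\begin{Theo}\label{main}
Let $R$ be a domain essentially of finite type over a field of characteristic zero. The following are equivalent.
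\begin{enumerate}[(i)]
\item $R$ is of klt type.
\item For every prime $\fp$ and every ideal $I\subseteq R_\fp$ we have $I^\dagger=I$.
\end{enumerate}
If $R$ is of finite type over an uncountable field, they are also equivalent to
\begin{enumerate}[(i)]
\setcounter{enumi}{2}
\item For every ideal $I\subseteq R$ we have $I^\dagger=I$.
\end{enumerate}
\end{Theo}
\begin{proof}
By Corollary \ref{kltclosed}, (i) implies (ii) and (iii). Either of these forces $R$ to be normal, since $f\in(g)^\dagger$ whenever $f/g$ is integral. So let $R$ be normal and not of klt type, and let $\fp$ be minimal among the primes such that $R_\fp$ is not of klt type.

Write $R_\fp$ as the localisation, at a maximal ideal, of a normal affine domain $R_0$ over a field $k_0$ which is algebraically closed in $R_0$. Choose a Noether normalisation of $R_0$, and let $k$ be the algebraic closure of $k_0$. Then $R_0\otimes_{k_0}k\subseteq R_0^+$ is a normal domain. The klt type property ascends to it by pulling back a boundary. It also descends, since it is equivalent to \eqref{criterion} for some $m\geq 2$, and $\theta$ and $\fa_m$ are defined over $k_0$. So $R_0\otimes_{k_0}k$, with a maximal ideal over the given one, is as in Situation \ref{sit2}.

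The pair $(M,z)$ of Proposition \ref{finitistic} descends to a pair $(M',z)$ over $R_0\otimes_{k_0}k'$, for some finite Galois extension $k'$ of $k_0$. The module $M'\otimes_{R_0}R_0^+$ is a finite product of conjugates of $M\otimes_{R_0\otimes k}R_0^+$, and conjugation preserves degrees. Hence $z$ is negligible in it. Now regard $M'$ as an $R_\fp$-module of finite length. Passing to a quotient, we may assume that $z\neq0$ generates its socle, so that $M'$ embeds in the injective hull of the residue field. As $R_\fp$ is approximately Gorenstein (\cite{Ho}), $M'$ embeds in $R_\fp/I$ for some $\fp R_\fp$-primary ideal $I$. Let $f\notin I$ represent $z$. Lemma \ref{move}, applied to $R_0$, gives $0\neq c\in R_\fp$ which is integral over all powers of $(IR_\fp^+:f)$. So $f\in I^\dagger$, and (ii) fails.

Suppose now that $R$ is of finite type over an uncountable field. We may assume $f,c\in R$, and we replace $I$ by $I\cap R$. For each $n$ there is $s_n\in R\setminus\fp$ such that $c$ is integral over $(IR^+:f)^n$ after inverting $s_n$. By uncountability there is a maximal ideal $\mathfrak n\supseteq\fp$ containing no $s_n$. As $f\notin IR_{\mathfrak n}$, we have $f\notin I'=I+\mathfrak n^j$ for some $j$. Let $\nu$ be a non-negative real valuation on $R^+$. If $\nu$ vanishes on some $a\in\mathfrak n$, then $a^jf\in I'$. Otherwise $\nu(s_n)=0$ for all $n$, and $(IR^+:f)$ contains an element of value at most $\nu(c)/n$ for every $n$. Hence $f\in I'^\dagger$, and (iii) fails.
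\end{proof}

\begin{Rem}
We have not proved that (iii) implies (i) for local rings or over countable fields. The missing point is whether (iii) passes to localisations.
\end{Rem}

\section{Consequences of the vanishing theorem}
In this section we apply Theorem \ref{vanishing} to rings which need not be of finite type. We write $\Kos(f_1,\dots,f_n)$ for the Koszul complex in degrees $-n,\dots,0$.

\begin{Prop}\label{koszul}
Let $R$ be a noetherian domain, $Y$ the blow-up of a non-zero ideal, and $I=(f_1,\dots,f_n)$. If $f\in R$ maps to zero in $H^0(\Kos(f_1,\dots,f_n)\otimes\RG(Y,\OO_Y))$, then $f\in I^\dagger$.
\end{Prop}
\begin{proof}
If $I=0$ then $f=0$, so assume $I\neq0$. Compute $\RG(Y,\OO_Y)$ by the \v Cech complex of the standard charts. The hypothesis then involves only finitely many elements of $R$. So it already holds for a finitely generated $\QQ$-subalgebra $R_0$, the ideal $I_0=(f_1,\dots,f_n)R_0$ and a blow-up $Y_0$ of $\Spec R_0$. If $R_0$ is a field there is nothing to prove. Otherwise choose a Noether normalisation $A\subseteq R_0$. Then $Y_0$ is the preimage of $\Spec A$ in a model. By Theorem \ref{vanishing} the cone of $A^+\to\RG(Y_0^+,\OO)$ has negligible cohomology. Hence the kernel of
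\[A^+/I_0A^+\to H^0(\Kos(f_1,\dots,f_n)\otimes\RG(Y_0^+,\OO))\]
is negligible. It contains $f$, and Lemma \ref{move} gives $f\in I^\dagger$.
\end{proof}

As in \cite{RSS}, an $R^+$-module is \emph{almost zero} with respect to a valuation if each of its elements is annihilated by elements of arbitrarily small value.

\begin{Theo}\label{almostCM}
Let $(R,\fm)$ be an excellent local domain containing $\QQ$, let $x_1,\dots,x_d$ be a system of parameters, and let $\nu$ be any non-negative real valuation on $R^+$. Then for $0\leq j<d$ the modules
\[\bigl((x_1,\dots,x_j)R^+:x_{j+1}\bigr)/(x_1,\dots,x_j)R^+\qquad\text{and}\qquad H^j_\fm(R^+)\]
are almost zero. In particular, $(x_1,\dots,x_j):_Rx_{j+1}\subseteq(x_1,\dots,x_j)^\dagger$.
\end{Theo}
\begin{proof}
A relation $x_{j+1}f\in(x_1,\dots,x_j)R^+$ already holds in a finite extension $S$ of $R$. Let $Y\to\Spec S$ be a resolution given by a blow-up. Put $C=\RG(Y,\OO_Y)$ and $C_i=\Kos(x_1,\dots,x_i)\otimes C$. By Theorem \ref{KV}(b) the complex $C_d\simeq\Kos(x_1,\dots,x_d)\otimes\RG_\fm C$ has no cohomology in negative degrees. The same holds for all $C_i$ by descending induction and Nakayama's lemma, since $H^p(C_i)/x_{i+1}H^p(C_i)$ embeds in $H^p(C_{i+1})$. So $x_{j+1}$ acts injectively on $H^0(C_j)$ (cf.\ \cite{EMRS}). Hence $f$ maps to zero in $H^0(C_j)$, and $f\in((x_1,\dots,x_j)S)^\dagger$ by Proposition \ref{koszul}.

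This proves the assertion on colon ideals, for every system of parameters. Almost zero modules are stable under subquotients, extensions and direct limits. So the usual induction on the number of elements shows that the Koszul cohomology of $R^+$ on $x_1^n,\dots,x_d^n$ is almost zero in degrees below $d$. Now pass to the limit over $n$.
\end{proof}

\begin{Cor}\label{BrSk}
Let $I=(f_1,\dots,f_n)$ be an ideal in a noetherian domain containing $\QQ$. Then $\overline{I^n}\subseteq I^\dagger$.
\end{Cor}
\begin{proof}
Let $I\neq0$ and $f\in\overline{I^n}$, and let $Y$ be the blow-up of $I\cdot(I^n,f)$. Then $\NN=I\OO_Y$ is invertible. Moreover, $\NN^n$ is a reduction of the invertible ideal $(I^n,f)\OO_Y$, hence equal to it. So $f$ is a section of $\NN^n$. The complex $\Kos(f_1,\dots,f_n)\otimes\OO_Y$ has an exact subcomplex with $(\NN^{n-j})^{\oplus\binom nj}$ in degree $-j$. Thus $f$ vanishes in hypercohomology and Proposition \ref{koszul} applies.
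\end{proof}

For instance, $x_0^d\in(x_1,\dots,x_d)^\dagger$ in $k[x_0,\dots,x_d]/(x_0^n+\dots+x_d^n)$ for all $d\geq2$, and likewise in its completion at the origin (cf.\ \cite[Question 4.2]{RSS}).

\begin{Cor}
An excellent local domain $(R,\fm)$ containing $\QQ$ and having a dualising complex has rational singularities if and only if $I^\dagger=I$ for every ideal $I$ generated by a system of parameters.
\end{Cor}
\begin{proof}
We may assume $d=\dim R\geq1$. Let $Y$ be a resolution given by a blow-up. Recall that $R$ has rational singularities if and only if it is normal and Cohen-Macaulay and $H^0(Y,\omega_Y)=\omega_R$. In this case Proposition \ref{split} with $\Lambda=0$ gives $I^\dagger\omega_R\subseteq I\omega_R$. For a parameter ideal $I$ the module $\omega_R/I\omega_R$ is faithful over $R/I$, so $I^\dagger=I$.

Conversely, an ideal generated by part of a system of parameters is an intersection of parameter ideals, so it is dagger closed as well. The case of principal ideals shows that $R$ is normal, and $R$ is Cohen-Macaulay by Theorem \ref{almostCM}. A class in the kernel of $H^d_\fm(R)\to H^d_\fm(\RG(Y,\OO_Y))$ is represented by some $f$ modulo a parameter ideal $I$ for which the hypothesis of Proposition \ref{koszul} holds. Then $f\in I^\dagger=I$. So this map is injective, and local duality gives $H^0(Y,\omega_Y)=\omega_R$.
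\end{proof}

\end{document}
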